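\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\End}{\mathrm{End}}
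\newcommand{\trdeg}{\mathrm{trdeg}}

\title[Unlikely intersections and Galois conjugation]{Unlikely intersections in families of projective varieties and Galois conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 11G35, 14D07, 14F30}
\keywords{unlikely intersections, algebraic cycles, $p$-adic periods, Ax--Schanuel}

\begin{document}

\begin{abstract}
Consider a smooth projective family over $\Qbar$ with simple monodromy, whose base has any dimension. We prove that the fibers with an atypically small motivic Galois group, or an atypically small Galois image, are not Zariski dense, provided that the family is unrelated to sufficiently many of its successive Galois conjugates. This is a case of the Zilber--Pink conjecture that reaches beyond Shimura varieties and includes isolated points, with no condition on their height, degree or reduction. Without the hypothesis on the conjugates, we show that the fields generated by such points have bounded local degree at most places above a large range of primes. We give applications to cycles on hypersurfaces and to the open image problem for abelian varieties.
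\end{abstract}

\maketitle

\section{Introduction}

Let $\cA$ be an abelian scheme over a curve, and let $\mathcal{C}\subseteq\cA$ be a curve that lies in no proper subgroup scheme, all over $\Qbar$. Barroero and Capuano \cite{BC} proved that $\mathcal{C}$ has only finitely many points in flat subgroup schemes of codimension at least $2$. They observed that this falls short of Pink's Conjecture 6.1 \cite{Pink} because some fibers have extra endomorphisms. Behind that remark lies a question which makes sense for any family of varieties: how often does a fiber carry more algebraic cycles than a dimension count allows?

For abelian varieties much has been achieved since. Flat subgroup schemes in higher dimension are treated in \cite{GH}, \cite{BCGT} and \cite{OAI1}, and various exceptional fibers over curves in \cite{DO} and \cite{Papas}. A proof of the Zilber--Pink conjecture for all mixed Shimura varieties has just been announced in \cite{OAI2}. We know that preprint only through \cite{ADEF}, and we do not use it.

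Most families, such as hypersurfaces of large degree, are not governed by a Shimura variety. The conjecture was formulated for them by Klingler \cite{Klingler}. Baldi, Klingler and Ullmo \cite{BKU} settled its geometric part, which concerns special subvarieties of positive period dimension, and there are results for bases that are not defined over $\Qbar$ (see \cite{KT}, \cite{ADEF}). These works leave open the isolated points on a base defined over $\Qbar$. Such points are the subject of this article.

Let $f:\cX\to S$ be a smooth projective morphism over a number field $k$, where $S$ is smooth and geometrically irreducible of dimension $d$. Let $r$ be the rank of $V=R^\nu f_*\Q$, and let $\g$ be the Lie algebra of its algebraic monodromy group. \emph{We always assume that $\g$ is absolutely simple and that the period map is generically finite.} The period domain has dimension $h=\dim\g/\Fil^0\g$.

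For $s\in S(\Qbar)$ and a prime $p$, let $\m_{s,p}$ be the Lie algebra of the Zariski closure of the Galois image on $H^\nu(\cX_s,\Q_p)$. It is a de Rham representation at each place above $p$. We say that $s$ is \emph{unlikely at $p$} if at all these places
$$
\dim D_{\rm dR}(\m_{s,p})/\Fil^0<h-d,
$$
and \emph{unlikely} if it is unlikely at every $p$. The Lie algebra of Andr\'e's motivic Galois group \cite{Andre} of $H^\nu(\cX_s)$ contains $\m_{s,p}$, and the comparison isomorphisms respect motivated cycles. So $s$ is unlikely whenever the orbit of the Hodge filtration under that group has dimension less than $h-d$. This is the condition in Pink's form of the conjecture.

Given two such families, with bases $S$ and $S'$, a \emph{link} is an irreducible subvariety of $S\times S'$ that dominates both factors and whose monodromy algebra is smaller than $\g\oplus\g'$. For abelian schemes with symplectic monodromy, a link exists exactly when the geometric generic fibers become isogenous over a common extension.

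\begin{theorem}\label{main}
Suppose that for some $\sigma\in\mathrm{Gal}(\Qbar/\Q)$ there is no link between $S$ and its conjugate $\sigma^iS$ for $0<i<r^4$. Then the unlikely points are not Zariski dense in $S$.
\end{theorem}

The hypothesis only excludes families whose field of moduli, up to links, has a Galois group of bounded exponent. In particular it excludes families defined over $\Q$, and for those we do not prove non-density. The next statement has no hypothesis on the conjugates.

\begin{theorem}\label{split}
There is a constant $C$ with the following property. For every $B>0$ there is a proper closed subset $S'\subset S$ such that, for all large $p$ and every embedding $\Qbar\to\Qbar_p$, all but at most $p^C$ of the points $s\notin S'$ that are unlikely at $p$ and satisfy $[k(s):k]\leq p^B$ have degree at most $C$ over $\Q_p$.
\end{theorem}

We give two applications of Theorem \ref{main}. The \emph{level} of $V$ is the largest $i$ with $\g^{i,-i}\neq0$. In level at least $3$ the whole Hodge locus is conjectured in \cite{BKU} to be non-dense.

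\begin{corollary}\label{level}
Assume the hypothesis of Theorem \ref{main}. Suppose that $V$ has level at least $3$ and that the endomorphisms of $V$ commuting with $\g$ have type $(0,0)$. Then, for $s$ outside a proper closed subset of $S$, every algebraic or motivated class in a tensor construction on $H^\nu(\cX_s)$ is annihilated by $\g$.
\end{corollary}

\begin{corollary}\label{open}
Let $\cA\to S$ be a principally polarized abelian scheme of relative dimension $g\geq d+2$ with $\g=\mathfrak{sp}_{2g}$, satisfying the hypothesis of Theorem \ref{main}. Then, for every $s\in S(\Qbar)$ outside a proper closed subset, the Galois image of $\cA_s$ is open in $\mathrm{GSp}_{2g}(\widehat\Z)$.
\end{corollary}

Corollary \ref{open} contains the Mumford--Tate conjecture for the fibers in question, about which the Zilber--Pink conjecture says nothing. Examples for both corollaries are in Section \ref{examples}.

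Let us describe the proof. As in the work of Lawrence and Venkatesh \cite{LV}, a small Galois image confines the $p$-adic period of a point to a small subvariety of a flag variety. As in Chabauty's method over number fields \cite{Siksek}, \cite{Dogra}, we consider many conjugates at once and apply an Ax--Schanuel theorem. The difficulty is that our points have unbounded degree, so that they may be wildly ramified. When $d>1$ they may also be extremely close to the boundary or to special subvarieties. We deal with this by letting $p$ grow like a small power of the number of points. In the spirit of Stepanov's method, we construct a polynomial in the periods that vanishes to high order, approximately, at all the points (Section \ref{aux}). It must then be very small along a $p$-adic arc (Sections \ref{ram} and \ref{tame}), which contradicts a lower bound (Section \ref{lower}). No heights are used. The proof goes through an ultraproduct and is not effective.

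\section{Reduction to two local statements}

We may replace $S$ by a generically finite cover of a dense open subset. We may also suppose that $d<h$, so that $r\geq3$ and $2d\leq r^2$. We put $n=r^4$.

By \cite{ALT} we can assume that $f$ extends to a semistable morphism over a smooth projective compactification of $S$ with simple normal crossings boundary, and that $k$ is Galois over $\Q$. We regard $S$ and its compactification as schemes $Y\subseteq\overline Y$ over $\Q$, so that the geometric components of $Y$ are the conjugates of $S$. We spread everything out over a localization of $\Z$ and consider only large primes. The logarithmic de Rham cohomology $\cH$ is a vector bundle on $\overline Y$, and its connection has nilpotent residues.

Cover $\overline Y$ by finitely many complements $U$ of ample divisors, on which $\cH$ is free. We choose them with \'etale coordinates $t_1,\dots,t_d$ such that the boundary is $t_1\cdots t_d=0$; some of the $t_j$ may be units. A \emph{frame} is a basis of a fiber of $\cH$, written as a matrix $\Pi$. A family of frames is horizontal if $d\Pi=A\Pi$, where $A=\sum A_j\,dt_j/t_j$.

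For $I\subseteq\{1,\dots,d\}$, let $Y_I$ be the product of $\mathbb{G}_m^I$ with the stratum of $U$ where exactly the $t_j$ with $j\in I$ vanish. The coordinates on $\mathbb{G}_m^I$ are again called $t_j$, and the restrictions of the $A_j$ to the stratum define a flat connection on $Y_I$. Let $z\in U$ be near the stratum and let $c\in\mathbb{G}_m^I$. The \emph{specialization} of $z$ with scale $c$ is the nearby point $y\in Y_I$ with $t_j(y)=t_j(z)/c_j$ for $j\in I$ and $t_j(y)=t_j(z)$ otherwise. For $y'$ near $y$ there is a transport matrix $T=T(z,y')$ with
\begin{equation}\label{transport}
dT=A(z)T-T\Big(A(y')+\sum_{j\in I}A_j(y')\frac{dc_j}{c_j}\Big).
\end{equation}
It is a power series with constant term $1$ in the quantities
\begin{equation}\label{smallvar}
t_j(z)\quad(j\in I),\qquad t_j(y)/t_j(y')-1\quad(1\leq j\leq d).
\end{equation}
Indeed, it is the product of the formal solution along the stratum and of the Taylor series of the connection on $Y_I$. By the usual recursions and the nilpotence of the residues, its coefficients of order $m$ are polynomials of degree $O(m)$ in $y,y'$, with denominator dividing $m!^{2r+1}$.

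Let $W=W(\Fbar)$ and $K_0=W[1/p]$, with Frobenius $\varphi$. We normalize the valuation by $v(p)=1$ and the logarithm by $\log p=0$. Let $\Phi$ be the lift of Frobenius $t_j\mapsto t_j^p$, on $U$ or on $Y_I$. Log crystalline cohomology \cite{HK} gives a horizontal map $F(t):\cH_{\Phi t}\to\cH_t$ such that $F$ and $p^CF^{-1}$ are integral, with $C$ independent of $p$.

Let $x$ be a point of $U$ over a perfect field of characteristic $p$, and $[x]$ its Teichm\"uller lift. Put $F_x=F([x])$. Put $N_j=A_j([x])$ if $t_j(x)=0$, and $N_j=0$ otherwise. There is a unique formal matrix $Q_x$ at $[x]$ with constant term $1$ such that $Q_x\prod t_j^{N_j}$ is horizontal.

\begin{lemma}\label{frob}
{\rm (a)} The matrix $Q_x$ converges on the residue polydisc of $x$. At points whose coordinates differ from those of $[x]$ by elements of valuation at least $p^{-B}$, the entries of $Q_x^{\pm1}$ have valuation at least $-C(B+1)$.

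{\rm (b)} For fixed $m$, the entries of $F$ and $p^CF^{-1}$ are congruent modulo $p^m$ to polynomials of degree $O_m(p)$.
\end{lemma}

\begin{proof}
Part (a) is Dwork's trick. The bound on the denominators shows that $Q_x^{\pm1}$ is integral where the differences have valuation at least $1$. Uniqueness gives $Q_x(t)=F(t)Q_{x^p}(\Phi t)F_x^{-1}$, and $B+1$ applications of $\Phi$ suffice to reach that region.

For (b), let $U'$ be another chart. Modulo $p^m$, the pull-back of a fixed function by either lift of Frobenius has degree $O_m(p)$ on $U\cap U'$. Hence so does the Taylor transport between the two lifts. The matrix $F$ is obtained from the Frobenius matrix of $U'$, which is regular on $U'$, by this transport and a change of basis. So its poles along $\overline Y\setminus U$ have order $O_m(p)$. The same applies to $p^CF^{-1}$.
\end{proof}

For a point $z$ of $Y$ or of $Y_I$ lying over this polydisc we put $\iota_z=Q_x(z)\exp(\sum N_j\log t_j(z))$. Wherever $T$ converges we have
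\begin{equation}\label{iota}
\iota_z=T(z,y')\,\iota_{y'}\exp\Big(\sum_{j\in I}N_j\log c_j\Big),\qquad F(y)\,\iota_{\Phi y}=\iota_yF_x.
\end{equation}

For a Lie subalgebra $\m\subseteq\mathfrak{gl}_r$, let $\mathcal{V}(\m)$ be the set of filtrations with the Hodge numbers of $V$ which are split by a grading element in $\m$ and satisfy $\dim\m/\Fil^0\m<h-d$. This is a constructible condition on $\m$ and the filtration together, and
\begin{equation}\label{dimV}
\dim\mathcal{V}(\m)<h-d.
\end{equation}
Indeed, the tangent space to the set of grading elements of $\m$ at a point $\mu$ lies in $[\mathfrak{gl}_r,\mu]\cap\m=[\m,\mu]$, and this maps to $\m/\Fil^0\m$.

We call $z\in Y(\Qbar_p)$, with reduction $x$, \emph{locally unlikely} if $\iota_z^{-1}\Fil_z\in\mathcal{V}(\m)$ for some Lie subalgebra $\m\subseteq\mathfrak{gl}_r(K_0)$ with $F_x\varphi(\m)F_x^{-1}=\m$.

\begin{lemma}\label{comparison}
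A point which is unlikely at $p$ is locally unlikely under every embedding $\Qbar\to\Qbar_p$.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer of the field of $z$. Lift $z$ to $\tilde z\in U(W[[u]])$ with $\tilde z(\pi)=z$ and $t_j(\tilde z)=u^{b_j}\epsilon_j(u)$, where the $\epsilon_j$ are units. The fiber over $z$ has a proper, vertical, log smooth model of Cartier type. By \cite{Niziol}, $D_{\rm st}$ of its \'etale cohomology is its Hyodo--Kato cohomology. By base change its log crystalline cohomology is given by $\tilde z^*\cH$. The Hyodo--Kato isomorphism is the value at $u=\pi$ of the unique Frobenius equivariant section of the reduction modulo $u$. By \eqref{iota}, that section is $Q_x(\tilde z)\exp(\sum N_j\log\epsilon_j)$, its source being $K_0^r$ with the Frobenius $F_x\varphi$. So $\iota_z$ differs from the Hyodo--Kato isomorphism by the exponential of a multiple of the monodromy operator.

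Now take $\m=D_{\rm st}(\m_{s,p})\otimes K_0$. It is stable under Frobenius and monodromy. It contains a grading element over $\Qbar_p$, because a filtered fiber functor on the representations of the Zariski closure of the Galois image is split by a cocharacter \cite{Ziegler}.
\end{proof}

\begin{lemma}\label{links}
There are finitely many links between components of $Y_{\Qbar}$. Their union $\cR$ is defined over $\Q$, and on a dense open subset it is an equivalence relation with classes of bounded size.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\mathrm{Aut}(\g_\R)$ be the monodromy group, and $\widetilde S$ the closure of the image of the universal cover of $S$ in the period domain. On a finite cover of a link the local systems $\g$ and $\g'$ are isomorphic. The isomorphism is unique, hence rational and of type $(0,0)$. So a link gives $\gamma:\g_\R\to\g'_\R$ with $\gamma\widetilde S=\widetilde S'$. As the period maps are generically finite, links are generically finite over both factors, and each $\gamma$ arises from finitely many of them.

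The stabilizer $\Gamma^+$ of $\widetilde S$ is closed, and its Lie algebra is an ideal, which is zero because $d<h$. Since $\Gamma\backslash\widetilde S$ has finite volume, $[\Gamma^+:\Gamma]$ is finite. This proves finiteness, and links compose as the $\gamma$ do. Finally, monodromy algebras are differential Galois algebras, so conjugates of links are links.
\end{proof}

Write $e(z)=[K_0(z):K_0]$. Our theorems will follow from the next two statements.

\begin{proposition}\label{propram}
For every $B$ there are a number $e_B$ and a nowhere dense closed set $Y'\subset Y$ such that, for large $p$, every locally unlikely $z\notin Y'$ with $e(z)\leq p^B$ has $e(z)\leq e_B$.
\end{proposition}

\begin{proposition}\label{proptame}
Fix $e$, and extend $\varphi$ to $K_0(p^{1/e})$ so that it fixes $p^{1/e}$. There are a number $C$ and a nowhere dense closed set $Y'\subset Y$ such that, for large $p$, all but at most $p^C$ of the locally unlikely points $z\notin Y'$ defined over $K_0(p^{1/e})$ satisfy $(z,\varphi^iz)\in\cR$ for some $0<i<n$.
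\end{proposition}

\section{Functional transcendence}

Consider a flat principal connection with regular singularities, in characteristic zero. The \emph{group} of an irreducible subvariety $Z$ of the base is the identity component of its differential Galois group, or equivalently of its algebraic monodromy group. We write $\delta_Z$ for its dimension. We shall use two standard facts.

\begin{itemize}
\item[(G1)] The group of a subvariety of $Y_I^n$ has unipotent radical. Indeed, the graded pieces of the monodromy weight filtration on $Y_I$ are polarizable integral variations of Hodge structure \cite{CK}, and these have semisimple connected monodromy \cite{Deligne}.
\item[(G2)] If $Z'\subseteq Z$ is defined over a larger field and contains a generic point of $Z$, then its group is normal in that of $Z$. Indeed, $Z'$ is the generic fiber of a family dominating $Z$. The fundamental group of a general fiber has normal image in that of the total space, whose image in $\pi_1(Z)$ has finite index.
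\end{itemize}

Groups with unipotent radical are sparse in the sense of Bl\'azquez-Sanz, Casale, Freitag and Nagloo (see \cite[Lemma 3.3]{Chiu}). Their Ax--Schanuel theorem takes the following form.

\begin{theorem}[\cite{BCFN}, Theorem A]\label{AS}
Let $(y,\Pi)$ be a horizontal point of the principal bundle, over a field with a set of derivations and algebraically closed constants $\mathsf{C}$. Let $Z$ be the locus of $y$ over $\mathsf{C}$, and suppose that its group has unipotent radical. Then
$$
\trdeg_{\mathsf{C}}\,\mathsf{C}(y,\Pi)\geq\delta_Z+\mathrm{rank}(y),
$$
where $\mathrm{rank}(y)$ is the rank of the Jacobian matrix of $y$.
\end{theorem}

We call an irreducible subvariety of a principal bundle \emph{transversal} if its tangent space and the leaf span the tangent space of the bundle at a general point. Over $\mathbb{C}$ this means that the local leaves through it fill an open set. Hence an irreducible variety containing a transversal one is transversal.

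\begin{corollary}\label{transv}
In Theorem \ref{AS}, suppose that the structure group is the group of $Z$. Then the locus $\cW$ of $(y,\Pi)$ over $\mathsf{C}$ is transversal.
\end{corollary}

\begin{proof}
Let $\rho$ be the dimension of the space of derivations of $\mathsf{C}(\cW)$ that are tangent to the leaves. The given derivations are combinations of these, so their field of constants is $\mathsf{C}$. The theorem gives $\dim\cW-\rho\geq\delta_Z$.
\end{proof}

\section{Ultraproducts and power series}\label{series}

We shall argue by contradiction along a sequence of primes $p\to\infty$. For each $p$ take a complete algebraically closed extension of $\mathbb{C}_p$, with value group $\R$ and residue field of infinite transcendence degree. Let $\LL$ be a nonprincipal ultraproduct of these fields. We use the same letters $p,W,K_0$ for the corresponding ultraproducts. An \emph{internal} object is an ultraproduct of objects in the factors. An infinite internal set is uncountable, and countably many internal conditions can be met if any finitely many of them can.

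From now on $C$ and $\theta$ denote standard positive constants. Polynomials and varieties have standard degree unless we call them internal. An element $a\in\LL$ is \emph{finite} if $v(a)\geq-C$ for some $C$, and \emph{small} if $v(a)\geq\theta$ for some $\theta$. Two points are \emph{close} if their coordinates differ by small elements.

The finite elements, modulo those of infinite valuation, form a field $\widehat\LL$. It is valued by the standard part of $v$. Its residue field $\FF$ has characteristic zero, and the elements of infinitesimal valuation have nonzero residue in $\FF$. Let $\kk\simeq\mathbb{C}$ be the ultraproduct of the fields $\Fbar$. It is the residue field of the henselian ring $W$, and we fix a section $\kk\subset W$.

For finite tuples of variables $\xi$ and $w$, let $R$ be the ring of series $\sum f_\alpha(\xi)w^\alpha\in\Q[\xi][[w]]$ such that, for some $C$,
$$
\deg f_\alpha\leq C(1+|\alpha|),\qquad v_\ell(f_\alpha)\geq-C|\alpha|/\ell\quad\text{for all primes }\ell>C.
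$$
It is stable under differentiation, and $(w)$ lies in its Jacobson radical. The entries of $T$ are series of this kind. We can evaluate $R$ at every point with $\xi$ integral and $w$ small.

\begin{lemma}\label{noeth}
The ring $R$ is noetherian, regular and excellent. If $\J$ is an ideal, then the monomials in $\xi$ of degree at most $M$ are congruent modulo $\J+(w)^K$ to rational combinations of $O((M+K)^{\dim R/\J})$ monomials in $\xi,w$.
\end{lemma}

\begin{proof}
Choose the leading monomial of a series by taking first the least degree in $w$, then the greatest degree in $\xi$, and then the lexicographic order. Choose finitely many elements of $\J$ whose leading monomials generate those of $\J$, and run the division algorithm. It terminates in each degree in $w$. A step that raises this degree by $m\geq0$ raises the degree in $\xi$ by at most $Cm$, and lowers $v_\ell$ by at most $Cm/\ell$ for $\ell>C$. So the quotients lie in $R$, and the chosen elements generate $\J$.

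The remainder of a monomial of degree at most $M$ involves, modulo $(w)^K$, only monomials of degree $O(M+K)$ outside the leading ideal. That ideal has the dimension of the associated graded ring of $R/\J$, which is $\dim R/\J$. Finally, $R$ is regular because $R/(w)=\Q[\xi]$, and excellent by the Jacobian criterion \cite[Theorem 102]{Matsumura}.
\end{proof}

For a prime $\J$, let $\Omega_\J$ be the vector space over $\mathrm{Frac}(R/\J)$ spanned by $d\xi,dw$ modulo $d\J$. As $\J R_\J$ is generated by $\mathrm{ht}\,\J$ elements, we have $\dim R/\J\leq\dim\Omega_\J$.

Let $\Sigma$ be an ultraproduct of finite sets of points, on which some of the variables $\xi$, say $a_1,\dots,a_l$, are constant. Suppose that the ideal $\J\subset R$ of $\Sigma$ is prime. For $f\notin\J$ let $\Sigma_f$ be the subset where $f\neq0$. Let $\kappa$ be the dimension of $\Omega_\J/\langle da_1,\dots,da_l\rangle$.

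\begin{lemma}\label{moving}
If a coordinate $x$ takes infinitely many values on every $\Sigma_f$, then $dx\notin\langle da_1,\dots,da_l\rangle$.
\end{lemma}

\begin{proof}
Otherwise we clear a denominator $f$ in the relation. For $P_1,\dots,P_m\in\Sigma_f$, consider the ring $R_m$ in $m$ copies of the variables, sharing the $a_i$, and the prime $\mathfrak{P}$ of the point $(P_1,\dots,P_m)$. The relation persists at each $P_i$. So the differentials of the field $\Q(x(P_1),\dots,x(P_m))$ span a space of dimension at most $l$ in $\Omega_{\mathfrak{P}}$.

We can choose the $P_i$ so that this field contains elements $x_0,\dots,x_l$ with $\Q$-linearly independent valuations, or of valuation zero with algebraically independent residues. Indeed, if the differences of values of $x$ have infinitely many valuations, they have uncountably many. If not, an infinite internal set of values has all its differences of the same valuation, and their ratios have uncountably many residues.

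By resolution of singularities for excellent $\Q$-schemes \cite{Temkin}, there is a regular projective model of $\mathrm{Spec}\,R_m/\mathfrak{P}$ on which the $x_i$ define morphisms to $\mathbb{P}^1$ and have normal crossings. Complete it at the center of $v$, obtaining a ring of formal power series over a field. In the first case the $x_i$ are units times monomials with independent exponents. In the second they are units with independent residues. In both cases their differentials are independent, as we see by applying continuous derivations. These derivations factor through $\Omega_{\mathfrak{P}}$, since $w$ vanishes at the center. This is a contradiction.
\end{proof}

\begin{lemma}\label{rank}
There is $f\notin\J$ such that, for all standard $M$ and $K$, the matrix of values on $\Sigma_f$ of the monomials in $\xi$ of degree at most $M$ has $O((M+K)^{\kappa+1/2})$ elementary divisors of valuation less than $K$.
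\end{lemma}

\begin{proof}
Take for $f$ a Jacobian minor which witnesses the value of $\kappa$. Put $m=2l+1$ and let $\J_m\subset R_m$ be the ideal of $\Sigma_f^m$. The $m$ copies of $f$ are not zero divisors modulo $\J_m$. Hence $\dim\Omega_{\mathfrak{P}}\leq m\kappa+l$ for every minimal prime $\mathfrak{P}$ of $\J_m$, and $\dim R_m/\J_m\leq m\kappa+l$.

We have $v(w)\geq\theta$ on all of $\Sigma$. By Lemma \ref{noeth}, the $m$-th Kronecker power of our matrix has $O((M+K)^{m\kappa+l})$ elementary divisors of valuation less than $mK$. Their number is at least the $m$-th power of the number we want to bound.
\end{proof}

\section{The auxiliary polynomial}\label{aux}

Both propositions will lead to the following situation. We have an irreducible locally closed $Z\subseteq Y_I^n$ over $\kk$, which is open in a smooth affine variety $Z^+$. We have an ultraproduct $\Sigma$ of finite sets of tuples $(z,c,y,y',\Pi)$, where
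\begin{itemize}
\item $z=(z_0,\dots,z_{n-1})\in Y^n$ is an integral point of $U^n$;
\item $y$, its specialization with the common scale $c$, is an integral point of $Y_I^n$;
\item $y'\in Z$ is integral on $Z^+$, and shares with $y$ a fixed set of coordinates that are \'etale on $Z$;
\item the quantities \eqref{smallvar} are small;
\item $\Pi=(\Pi_i)$ is a finite frame at $y'$.
\end{itemize}
We take for $w$ the quantities \eqref{smallvar}. We take for $\xi$ the affine coordinates of $z$, $y$ and $y'\in Z^+$, the entries of a fixed integral multiple $p^C\Pi$, and constants $a_i$ generating a field of definition of all the data. Certain internal subsets of $\Sigma$, among them $\Sigma$, are called \emph{large}. We assume the following.

\begin{itemize}
\item[(H1)] Each $z_i$ is a generic point of $Y$ over $\Q$, and $(z_i,z_j)\notin\cR$ for $i\neq j$.
\item[(H2)] For each tuple there are a Lie algebra $\m$ and a nilpotent matrix $N$ such that $\exp(N)\,(T(z_i,y'_i)\Pi_i)^{-1}\Fil_{z_i}\in\mathcal{V}(\m)$ for all $i$.
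\item[(H3)] All the $(y',\Pi)$ lie in one subvariety of the frame bundle over $Z$ which is a union of leaves and has fibers of dimension at most $\delta_Z+r^2$.
\item[(H4)] Each $z_i$ takes infinitely many values on a large set. If a large set is divided into two parts according to the vanishing of an element of $R$, then one part is large.
\end{itemize}

Replace $\Sigma$ by a large subset whose ideal $\J$ is maximal. For $f\notin\J$ the set $\Sigma_f$ is then large and has ideal $\J$. So $\J$ is prime and Section \ref{series} applies.

\begin{lemma}\label{kappa}
We have $\kappa\leq\delta_Z-r^2-2$. In particular $\dim Z>0$.
\end{lemma}

\begin{proof}
We work with the generic tuple over $\mathrm{Frac}(R/\J)$, which also satisfies (H1)--(H3), and with the $\kappa$-dimensional space of derivations dual to $\Omega_\J/\langle da_i\rangle$. Let $\mathsf{C}$ be the algebraic closure of the constants. By Lemma \ref{moving}, no $z_i$ is constant. As the period map is generically finite, the locus of $z_i$ over $\mathsf{C}$ has infinite monodromy. By (G2) its group has dimension $\delta=\dim\g$. If the algebra of the locus of $(z_i,z_j)$ were the graph of an isomorphism, then by (G2) the locus over $\Qbar$ would be a link. By Goursat's lemma, the locus of $z$ over $\mathsf{C}$ therefore has a semisimple group of dimension $n\delta$.

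Without adding constants, we adjoin a horizontal frame $\Pi^0$ at $y'$ and logarithms $\ell_j$ of the $c_j$. Write $\Pi=\Pi^0\Lambda$. By (H3), $\Lambda$ lies in a constant variety of dimension at most $\delta_Z+r^2$. For $j\in I$ the matrices $N_{ij}=(\Pi^0_i)^{-1}A_j(y'_i)\Pi^0_i$ are constant. By \eqref{transport},
$$
\Pi^1_i=T(z_i,y_i')\,\Pi_i^0\exp\Big(\sum_{j\in I}\ell_jN_{ij}\Big)
$$
is a horizontal frame at $z_i$. A derivation killing $z$, $c$ and $\Lambda$ kills all the variables, so these have rank $\kappa$ together. Theorem \ref{AS} for $(z,\Pi^1)$ then gives
$$
\trdeg_{\mathsf{C}}\,\mathsf{C}(z,\Pi^1,c,\Lambda)\geq n\delta+\kappa.
$$

On the other hand, take $\m$ and $N$ as in (H2). The field $\mathsf{C}_1=\mathsf{C}(\Lambda,c,\ell,\m,N)$ has transcendence degree at most $(\delta_Z+r^2)+2d+r^4/4+r^2$ over $\mathsf{C}$. Each $(z_i,\Pi^1_i)$ lies in a torsor under the monodromy group, defined over $\mathsf{C}$. On its fiber at $z_i$, the map $\Pi\mapsto\Pi^{-1}\Fil_{z_i}$ has fibers of dimension $\delta-h$. By (H2) and \eqref{dimV}, the image of $\Pi_i^1$ has transcendence degree less than $h-d$ over $\mathsf{C}_1$. So $(z_i,\Pi_i^1)$ has transcendence degree at most $\delta-1$ over $\mathsf{C}_1$. Comparing the two estimates, we find
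$$
\kappa\leq\delta_Z+3r^2+r^4/4-n\leq\delta_Z-r^2-2.\qedhere
$$
\end{proof}

We write $\|G\|$ for the largest absolute value of a coefficient of $G$.

\begin{proposition}\label{siegel}
After replacing $\Sigma$ by a large subset, the following holds. Let $\vartheta$ be a tuple of at most $\dim Z+1$ derivations with integral polynomial coefficients in the coordinates of $(y',p^C\Pi)$. Let $\mathbf{x}$ be any $\dim Z+\delta_Z-r^2$ of these coordinates. Then for every standard $\lambda$ there are a standard $M\geq1$ and a polynomial $G(\mathbf{x})$ of degree at most $M$ with $\|G\|=1$ and
$$
v(\vartheta^\alpha G)\geq\lambda^2M\quad\text{on }\Sigma,\qquad\text{for all }|\alpha|\leq\lambda M.
$$
Its coefficients can be taken in any field over which $\vartheta$ and the $(y',\Pi)$ are defined.
\end{proposition}

\begin{proof}
We pass to the set $\Sigma_f$ of Lemma \ref{rank}. The $\vartheta^\alpha G$ have degree $O_\lambda(M)$. By that lemma there are $O_\lambda(M^{\kappa+1/2})$ points such that an integral polynomial of this degree vanishing at them has valuation at least $\lambda^2M$ on $\Sigma_f$. So it is enough to impose $O_\lambda(M^{\dim Z+\kappa+3/2})$ linear conditions. By Lemma \ref{kappa}, the number of unknowns has order at least $M^{\dim Z+\kappa+2}$.
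\end{proof}

\section{A lower bound along arcs}\label{lower}

Let $E\subset\widehat\LL$ be an algebraically closed subfield containing $p$. A tuple $\mathbf{x}$ in $\widehat\LL$ is \emph{thick} over $E$ if, for some $C$, we have $|G(\mathbf{x})|\geq C^{-\deg G}\|G\|$ for all polynomials $G$ over $E$. A tuple whose residues are algebraically independent over the residue field of $E$ is thick. If $\mathbf{x}$ is thick over $E$ and $\mathbf{x}'$ is thick over a field containing $E(\mathbf{x})$, then $(\mathbf{x},\mathbf{x}')$ is thick over $E$.

\begin{lemma}\label{basis}
If $\mathbf{x}$ is thick over $E$, so is every algebraically independent tuple $\mathbf{x}'$ of elements algebraic over $E(\mathbf{x})$.
\end{lemma}

\begin{proof}
We may assume that $\mathbf{x}'$ is a transcendence basis. Choose a nonzero $b\in E[\mathbf{x}]$ such that $b\mathbf{x}'$ is integral over $E[\mathbf{x}]$. Let $G$ have degree $M$ and $\|G\|=1$. The norm $G_1\in E[\mathbf{x}]$ of $b^MG(\mathbf{x}')$ has degree $O(M)$, and $|G_1(\mathbf{x})|\leq C^M|G(\mathbf{x}')|$. Fix a closed polydisc on which $b$ is invertible and all branches of $\mathbf{x}'$ are open immersions. The image of each branch contains a polydisc, so each factor of $G_1$ has supremum at least $C^{-M}$. The supremum norm is multiplicative. Hence $\|G_1\|\geq C^{-M}$, and the claim follows.
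\end{proof}

Let $\Delta$ be the disc $v(\varepsilon)>0$ in $\LL$, and let $\Delta'$ be the set of $\varepsilon$ with $v(\varepsilon)\geq p^{-C}$ for some $C$. Write $D_m=(d/d\varepsilon)^m/m!$ for any internal integer $m\geq 0$. An \emph{arc} in an irreducible $\kk$-variety $Z$ is a $\kk$-embedding $\gamma$ of $\overline{\kk(Z)}$ into the internal analytic functions on $\Delta$ with the following properties.

\begin{itemize}
\item[(A1)] Every element of the ring generated by the $D_m\gamma(f)$ has constant valuation on $\Delta$. The valuation of $\gamma(f)$ is infinitesimal for $f\neq0$.
\item[(A2)] If $f\notin\kk$, then $D_m\gamma(f)$ is not small for some $C$ and some $1\leq m\leq p^C$.
\end{itemize}

The constancy in (A1) holds if $\gamma(\kk(Z))$ lies in an ultraproduct of differential \emph{fields} of analytic functions, because a function without zeros has constant valuation. In that case $\gamma$ extends to $\overline{\kk(Z)}$ with the same property, since \'etale covers of a disc of degree less than $p$ are trivial \cite[Section 6.3]{Berkovich}.

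We regard $\gamma(\varepsilon)$ as a point of $Z$. Its reduction in $\FF$ is generic over $\kk$. Suppose that $Z$ carries a regular singular flat principal connection whose group $H$ has unipotent radical. Let $\Pi(\varepsilon)$ be a horizontal section along $\gamma$ which is finite on $\Delta'$; for a frame this includes its inverse. The \emph{tube} of the arc consists of the points
$$
\big(y,\;T(y,\gamma(\varepsilon))\,\Pi(\varepsilon)\big),\qquad\varepsilon\in\Delta',\quad y\in Z(\LL)\text{ close to }\gamma(\varepsilon),
$$
where $T$ is the Taylor transport.

\begin{proposition}\label{thick}
Let $E$ be countable, containing $\Pi(0)$ and a field of definition. Then some point of the tube generates over $E$ a field with a thick transcendence basis of size $\dim Z+\dim H$.
\end{proposition}

\begin{proof}
We use induction on $\dim Z$, the case of a point being trivial. We may replace $Z$ by finite covers of open subsets and translate $\Pi$ by a finite constant. So we can assume that the bundle is $\cT=Z\times H$.

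\emph{Step 1: a formal curve.} By (A2) and Lucas' congruence for binomial coefficients, there is a least $j$ such that some $D_{p^j}\gamma(f)$ is not small, and this $j$ is standard. For the same reason and by (A1), for every $\varepsilon_1\in\Delta$ we have
$$
\gamma(\varepsilon_1+\eta)=\gamma_1(\eta^{p^j})+\text{a series with uniformly small coefficients}.
$$
Reducing the coefficients of $\gamma_1$ of standard index, we obtain a nonconstant formal curve $\bar\gamma_1\in Z(\FF[[s]])$. Let $Z'$ be its Zariski closure over $\FF$, and $H'$ the group of $Z'$. By (G2), $H'$ is normal in $H$. By (A1), the relations over $\kk$ among the coefficients of $\bar\gamma_1$ do not depend on $\varepsilon_1$, and so neither does $H'$.

\emph{Step 2: a quotient.} Let $q:Z\to Z_1$ be the Shafarevich map of the monodromy representation in $H/H'$ \cite[Chapter 3]{Kollar}. It contracts a subvariety through a very general point exactly when that subvariety has finite monodromy in $H/H'$. So $q$ contracts $Z'$, and $\dim Z_1<\dim Z$. After passing to finite covers of open subsets, $\cT/H'$ is the pull-back of a bundle $\cT_1=Z_1\times H/H'$ with connection. The functions on $Z_1$ are constant on $\bar\gamma_1$. Hence $q\gamma(\varepsilon_1+\eta)$ is a series in $\eta^{p^{j+1}}$, up to small terms.

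We apply the inductive hypothesis to the arc $q\gamma$. It gives a point $P_1\in\cT_1$, lying over some $y_1$ close to $q\gamma(\varepsilon_1)$. Choose $y_0$ close to $\gamma(\varepsilon_1)$ with $q(y_0)=y_1$, and let $(y_0,\Pi_0)$ be the corresponding point of the tube. The fiber $\cT'$ of $\cT$ over $P_1$ consists of the $(y,\tau\Pi_0)$ with $q(y)=y_1$ and $\tau\in H'$. We use $(y,\tau)$ as coordinates on it. Let $E'\supseteq E(y_0,\Pi_0)$ be countable and algebraically closed, with a residue field $\bar E'$ containing the coefficients of $\bar\gamma_1$. By Lemma \ref{basis} and transitivity, it remains to find a point of the tube in $\cT'$ at which $\dim\cT'$ functions have residues algebraically independent over $\bar E'$.

\emph{Step 3: moving along the arc.} Choose $\eta$ so that $s=\eta^{p^j}$ has infinitesimal valuation $\rho\geq p^{-1/2}$. We can take $\rho$ larger than countably many prescribed infinitesimals. So we can arrange that the Taylor transport converges on the image of the disc around $\varepsilon_1$ of radius $|\eta|$. We can also arrange that every polynomial over $\bar E'$ which is nonzero on the horizontal lift of $\bar\gamma_1$ is nonzero on the reduction of its value at $s$, because its first term that is not small then dominates the later ones.

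As $s^p$ is small, $q\gamma$ stays close to $y_1$ on this disc. So there is $y$ close to $\gamma(\varepsilon_1+\eta)$ with $q(y)=y_1$. The corresponding point of the tube is $P=(y,T(y,y_0))\in\cT'$. The locus $\cW$ over $\bar E'$ of its reduction contains the Zariski closure of the horizontal lift of $\bar\gamma_1$. By Corollary \ref{transv}, $\cW$ is transversal in the reduction of $\cT'$.

\emph{Step 4: moving across the tube.} Choose tuples of functions $\mathbf{a},\mathbf{b}$ on $\cT'$ with integral coefficients in $E'$, which reduce to a transcendence basis and to local equations of $\cW$ at its generic point. Then $v(\mathbf{b}(P))>2\theta$ for some rational $\theta$. Move $P$ along its leaf in $\cT'$, adding $p^\theta\zeta$ to \'etale coordinates of $y$, where the residues of $\zeta$ are generic over $\bar E'$ and the reduction of $P$. The new point is still in the tube, and the residues of $\mathbf{a}$ are unchanged. The residues of $\mathbf{b}/p^\theta$ are linear forms in those of $\zeta$, and these forms are independent by transversality. So $(\mathbf{a},\mathbf{b}/p^\theta)$ is the tuple we need.
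\end{proof}

In both applications, $Z^+$ will have \'etale coordinates $x_b$, invertible on $Z$, such that the connection matrices of the $x_b\,\partial/\partial x_b$ are regular on $Z^+$. We let $\vartheta_b$ be their horizontal lifts. They act linearly on frames. The value of a polynomial $G$ at a point of the tube is
\begin{equation}\label{taylor}
\sum_\beta(\vartheta^\beta G)(\gamma(\varepsilon),\Pi(\varepsilon))\,\frac{\mathbf{l}^\beta}{\beta!},\qquad \mathbf{l}_b=\log\frac{x_b(y)}{x_b(\gamma(\varepsilon))},
\end{equation}
and the $\mathbf{l}_b$ are small.

\section{Ramified points}\label{ram}

\begin{proof}[Proof of Proposition \ref{propram}]
If the statement fails, we obtain in an ultraproduct a locally unlikely point $z_0$, generic over $\Q$, with $e(z_0)$ infinite and at most $p^B$. By Lemma \ref{links} we can choose conjugates $z_1,\dots,z_{n-1}$ of $z_0$ over $K_0$ such that (H1) holds. They all have the same reduction $x$, the same algebra $\m$ and the same valuations $v(t_j)$. The field $K=K_0(z)$ has degree $e\leq p^{nB}$. Let $\pi$ be a uniformizer, with Eisenstein polynomial $\mathsf{E}(u)$.

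\emph{The set $\Sigma$.} Let $I$ be the set of $j$ for which $t_j(z_0)$ is small. Let $c_j$ be the power of $\pi$ with the same valuation, and let $y$ be the specialization of $z$. It has a reduction in $Y_I^n(\FF)$. Let $Z$ be a sufficiently small open subset of the locus of this reduction over $\kk$. By Hensel's lemma there is $y'\in Z(K)$ close to $y$ and sharing a set of \'etale coordinates with it. Nonzero elements of $\kk(Z)$ have infinitesimal valuation at $y'$.

Take a smooth projective compactification of $Z$ over $\kk$, with normal crossings boundary, which maps to $\overline Y^n$. Choose an affine chart $Z^+$ mapping to $U^n$, on which $y'$ is integral, and with \'etale coordinates $x_b$ in which the $t_j$ are monomials times units. We shrink $Z$ so that the $x_b$ are invertible on it. Now lift each $x_b(y')$ to a power of $u$ times a unit of $W[[u]]$. This gives $\tilde y\in Z^+(W[[u]])$ with $\tilde y(\pi)=y'$. We have $t_j(\tilde y_i)=u^{b_j}\epsilon_{ij}(u)$ with units $\epsilon_{ij}$, where $b_j$ does not depend on $i$. Put
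$$
\Pi_i(u)=Q_x(\tilde y_i(u))\exp\Big(\sum_jN_j\log\epsilon_{ij}(u)\Big),\qquad N=\sum_jb_jN_j.
$$
Then $\Pi(u)u^N$ is horizontal along $\tilde y$. By Lemma \ref{frob}, $p^C\Pi(u)^{\pm1}$ is integral on the disc $v(u)\geq1/2e$ for a suitable $C$.

Let $\Sigma$ be the set of conjugates over $K_0$ of $(z,c,y,y',\Pi(\pi))$, and call only $\Sigma$ large. Condition (H2) follows from \eqref{iota}. The horizontal frame $\Pi(u)u^N$ lies in a torsor under the Galois group of $Z$, defined over $K_0$. Since $\log u$ is transcendental over $K_0((u))$, so does $\Pi(u)$, and this gives (H3). All the constants $a_i$ can be taken in $K_0$, which gives (H4).

We apply Proposition \ref{siegel} to the $\vartheta_b$ together with the derivation $\vartheta_0:\Pi\mapsto\Pi N$. For each $\mathbf{x}$ and each $\lambda$ divisible by $4$ we obtain a polynomial $G$. Let $E$ be a countable field containing the images of all their coefficients.

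\emph{The upper bound.} Put $m=\lambda M$. For $|\beta|\leq m/2$, consider $\psi(u)=(\vartheta^\beta G)(\tilde y(u),\Pi(u))$. It is integral for $v(u)\geq1/2e$. Along our curve, $u\,d/du$ is a combination of $\vartheta_0$ and the $\vartheta_b$ with coefficients in $W[[u]]$. So $(u\,d/du)^i\psi$ has valuation at least $\lambda m$ at all roots of $\mathsf{E}$, for $i\leq m/2$.

Write $\psi=\mathsf{E}^{m/2}\psi_1+\psi_2$, where $\psi_2$ is the Hermite interpolation polynomial. We have $v(\mathsf{E}'(\pi))\leq1+v(e)\leq1+nB$. So $v(\psi_2)\geq\lambda m-Cm$ on the disc, and this is at least $m$ for large $\lambda$. On the circle $v(u)=1/2e$ we have $v(\mathsf{E})=1/2$, whence $v(\psi_1)\geq-m/4$ on the whole disc. As $v(\mathsf{E})\geq1$ for $v(u)\geq1/e$, we conclude that
\begin{equation}\label{schwarz}
v(\psi(u))\geq m/4\qquad\text{for }v(u)\geq1/e.
\end{equation}

\emph{The arc.} Take $u_0$ such that $u_0/\pi$ is a unit whose residue is transcendental over $\Fbar$ in each factor, and put $\gamma(\varepsilon)=\tilde y(u)$ with $u=u_0+\pi\varepsilon$. Nonzero meromorphic functions over $\mathbb{C}_p$ have no zeros or poles on this disc. Let $f$ be a nonzero regular function on $Z^+$. Since $v(f(y'))$ is infinitesimal, $f(\tilde y)$ is congruent modulo $p$ to $u^b$ times a unit, with $b/e$ infinitesimal. This proves (A1).

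It also shows that the valuation $v\circ\gamma$ of $\overline{\kk(Z)}$ has residue field $\kk$. So for $f\notin\kk$ there is $a\in\kk$ with $v(\gamma(f-a))\neq0$. A standard power of $f-a$ is then an element of $\kk(Z)$ times a unit with residue $1$. After scaling, its image is congruent modulo the maximal ideal to $(u/u_0)^b$ with $0<|b|<e$. The coefficient of $\varepsilon^{p^{v(b)}}$ in this series is a unit, which proves (A2).

Along $\gamma$ we use the horizontal frame $\Pi(u)\exp(N\log(u/u_0))$, which is finite on $\Delta'$. Proposition \ref{thick} and Lemma \ref{basis} give a point of the tube and a tuple $\mathbf{x}$ at which $v(G)\leq CM$, with $C$ independent of $\lambda$. The exponential factor acts on $G$ as $\exp(\log(u/u_0)\vartheta_0)$, and $\vartheta_0^{rM}G=0$. So, for large $\lambda$, \eqref{schwarz} and \eqref{taylor} give $v(G)\geq\theta\lambda M-CM$ at the same point, with $\theta$ and $C$ independent of $\lambda$. For large $\lambda$ this is a contradiction.
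\end{proof}

\section{Points of bounded ramification}\label{tame}

\begin{proof}[Proof of Proposition \ref{proptame}]
Put $\pi=p^{1/e}$ and $K=K_0(\pi)$. Call an internal set \emph{large} if it has more than $p^C$ elements for every $C$. If the statement fails, we obtain a large set of locally unlikely $z_0\in Y(K)$ such that the points $z_i=\varphi^iz_0$ satisfy (H1). Condition (H4) is clear. We may assume that the chart $U$ and the set $I=\{j:v(t_j(z_0))>0\}$ are the same for all of them. We take for $c_j$ the power of $\pi$ with the valuation of $t_j(z_0)$. The specializations then satisfy $y_{i+1}\equiv\Phi(y_i)$ modulo $\pi$.

\emph{The set $\Sigma$.} Call an internal subvariety of $Y_I^n$ over $\Fbar$ \emph{moderate} if its degree is at most $p^C$ for some $C$. Choose an irreducible moderate $\bar Z$ of least dimension that contains the residues modulo $\pi$ of the $y$ for a large subset, and pass to this subset. We may then discard any moderate proper closed subset of $\bar Z$. In particular $y_{i+1}=\Phi(y_i)$ holds on all of $\bar Z$.

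Let $Z=Z^+$ be a smooth affine open subset of the Zariski closure of $\bar Z$ over $\kk$, with \'etale coordinates $x_b$ chosen among the $t_j(y_i)$. Shrink $\bar Z$ to a smooth affine variety inside $Z$. Let $y'\in Z(K)$ have the same residue and the same coordinates $x_b$ as $y$. The points $y'$ lie in the set $\mathcal{B}$ of integral points of $Z$ which belong to $\bar Z$ modulo $\pi$. In each factor, $\mathcal{B}$ is a smooth connected affinoid.

For $y'\in\mathcal{B}$ define $\Pi_0(y')=1$ and
$$
\Pi_{i+1}(y')=T(y'_{i+1},\Phi y'_i)\,F(y'_i)^{-1}\,\Pi_i(y').
$$
These matrices and their inverses are finite. Since $\log c_j=0$, \eqref{iota} gives
$$
T(z_i,y'_i)\Pi_i(y')=\iota_{z_i}\,\big(F_xF_{x^p}\cdots F_{x^{p^{i-1}}}\big)^{-1}\iota_{y'_0}^{-1}.
$$
The algebra attached to $z_i$ is $\varphi^i(\m)$, and $\m$ is stable under Frobenius. So (H2) holds with $N=0$.

Each $\Pi_i(y')$ is a horizontal map $\cH_{y_0'}\to\cH_{y'_i}$. Thus $\Pi(y')$ becomes horizontal once it is multiplied on the right by a horizontal frame at $y'_0$. Locally on $\mathcal{B}$, it therefore lies in the closure of the union of the diagonal $\mathrm{GL}_r$-translates of one torsor under the Galois group of $Z$. By analytic continuation this holds on all of $\mathcal{B}$, and (H3) follows.

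By Lemma \ref{kappa}, $Z$ and hence $\bar Z$ have positive dimension. The $\vartheta_b$ act linearly on the matrices $\Pi_i\Pi_0^{-1}$, and we apply Proposition \ref{siegel} with this action. We obtain polynomials $G$ over $K$, and a countable field $E$ as before.

\emph{The upper bound.} Put $m=\lambda M$ and $\psi_\beta(y')=(\vartheta^\beta G)(y',\Pi(y'))$. These functions are integral on $\mathcal{B}$, and they are the logarithmic partial derivatives of $\psi_0$. Consider the following property of a geometric point $\bar y$ of $\bar Z$:
\begin{equation}\label{witt}
v(\psi_\beta(y'))\geq m/4e\quad\text{for all }|\beta|\leq m/2\text{ and all Witt vector lifts }y'\in Z\text{ of }\bar y.
\end{equation}
By Taylor's formula it holds at the residues of all points of $\Sigma$. By Lemma \ref{frob}(b), it is expressed by a formula in a standard number of Witt components, with polynomials of degree at most $p^C$, where $C$ depends on $m$. By effective quantifier elimination \cite{Heintz}, it defines a constructible set with moderate closure. By the minimality of $\bar Z$, \eqref{witt} holds at the generic point of $\bar Z$.

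\emph{The arc.} In each factor, cut $\bar Z$ down to a curve by generic hyperplanes, over an algebraically closed extension of $\Fbar$. Lift the generic point of this curve to a point of $Z$ with values in a Cohen ring of its function field. Expanding in a separating variable around a generic point embeds the fraction field of this ring, as a differential field, into the analytic functions on $\Delta$. This defines $\gamma$ and gives (A1). A nonconstant algebraic function on $Z$ is nonconstant on $\bar Z$, hence on the generic curve, where it has degree at most $p^C$. So modulo the maximal ideal its expansion has a nonzero term of positive order at most $p^C$, which gives (A2). The $\psi_\beta\circ\gamma$ have constant valuation, so the bound in \eqref{witt} holds along the whole arc.

Multiply $\Pi(\gamma(\varepsilon))$ on the right by a horizontal frame along the first component of $\gamma$. By Lemma \ref{frob}(a) we obtain a horizontal frame which is finite on $\Delta'$. Take the point of the tube given by Proposition \ref{thick}. Its coordinates $(y,\Pi_i\Pi_0^{-1})$ have transcendence degree at least $\dim Z+\delta_Z-r^2$ over $E$. By Lemma \ref{basis} some tuple $\mathbf{x}$ is thick, so that $v(G)\leq CM$ at this point. But \eqref{taylor} and \eqref{witt} give $v(G)\geq\theta\lambda M$, with $\theta$ and $C$ independent of $\lambda$. This is again a contradiction.
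\end{proof}

\section{Proof of Theorems \ref{main} and \ref{split}}

Let $e_1$ be given by Proposition \ref{propram} for $B=1$, and let $C$ be given by Proposition \ref{proptame} for $e=e_1!$. Now take any $B$, and let $z$ be locally unlikely with $e(z)\leq p^B$. If $p$ is large and $z$ avoids a nowhere dense closed set, then $e(z)\leq e_B\leq p$, and therefore $e(z)\leq e_1$. So $z$ is tamely ramified and defined over $K_0(p^{1/e})$. Hence, with at most $p^C$ exceptions,
\begin{equation}\label{final}
(z,\varphi^iz)\in\cR\quad\text{for some }0<i<n.
\end{equation}
Note that $C$ does not depend on $B$.

If \eqref{final} holds, all the points $\varphi^{ij}z$ lie in one class of $\cR$. By Lemma \ref{links}, a bounded power of $\varphi$ fixes $z$, so $z$ has bounded degree over $\Q_p$. Together with Lemma \ref{comparison}, this proves Theorem \ref{split}.

For Theorem \ref{main} take $B=C+1$, and suppose that the unlikely points are dense. Then there are arbitrarily large finite sets of them that are stable under $\mathrm{Gal}(\Qbar/k)$ and avoid the closed set above. Let $D$ be the size of such a set. By Chebotarev's theorem, for large $D$ there are a prime $p$ with $p^C<D\leq p^{C+1}$ and an embedding $\Qbar\to\Qbar_p$ for which $\varphi$ acts on $k$ as $\sigma$. All our points have $e(z)\leq D\leq p^B$, so one of them satisfies \eqref{final}. But $\varphi^iz$ lies in $\sigma^iS$, and there is no link between $S$ and $\sigma^iS$. \qed

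\section{Some consequences of Theorem \ref{main}}

\begin{proof}[Proof of Corollary \ref{level}]
Cycles spread out over $\Qbar$, so it suffices to treat $s\in S(\Qbar)$. By \cite[Section 5]{Andre}, the motivic Galois group of $s$ normalizes $\g$. Let $\h\subseteq\g$ be the Lie algebra of its image in $\mathrm{Aut}(\g)$, and write $\g^i=\g^{i,-i}$. By our hypothesis on the commutant, $\h$ and the motivic Lie algebra have the same components in nonzero degree. By Theorem \ref{main} we may assume that the orbit $\mathcal{O}$ of the Hodge filtration under $\h$ has codimension at most $d$.

In a torsor over $S$ under the monodromy group, take a component $\cW$ of the locus $\Pi^{-1}\Fil\in\mathcal{O}$ that dominates $S$. Then $\dim\cW\geq\dim\g$. Suppose that $\h+\Fil^{-1}\g\neq\g$. By Griffiths transversality $\cW$ is not transversal, so the derivations of its function field tangent to the leaves have rank $\rho>\dim\cW-\dim\g\geq0$. By (G2) the locus of the base point over their constants has monodromy algebra $\g$. Theorem \ref{AS} gives $\dim\cW\geq\dim\g+\rho$, a contradiction.

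So $\h$ contains $\g^i$ for $i\leq-2$, and by complex conjugation for $i\geq2$. In level at least $3$ these spaces generate $\g$ \cite[Section 7]{BKU}. Thus the motivic Lie algebra contains $\g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{open}]
By Theorem \ref{main} we may suppose that $s$ is not unlikely at some $p$. By Faltings' theorem, $\m_{s,p}$ is reductive. At some place we therefore get a reductive graded subalgebra $\h\subseteq\mathfrak{sp}_{2g}$ such that $\h^{-1}$ has codimension at most $d\leq g-2$ in the space of symmetric $g\times g$ matrices.

If $\h$ acted reducibly, it would lie in a graded subalgebra $\mathfrak{sp}_{2a}\oplus\mathfrak{sp}_{2g-2a}$ or $\mathfrak{gl}_g$. The codimension would be at least $a(g-a)$ or $g(g+1)/2-g^2/4$, and both are at least $g-1$. So $\h$ is irreducible. It contains a nilpotent element of rank one, because the symmetric matrices of rank one form a cone of dimension $g$. Hence $\h=\mathfrak{sp}_{2g}$ by \cite[Theorem 1.4]{Katz}. The Mumford--Tate group is then $\mathrm{GSp}_{2g}$ and the Mumford--Tate conjecture holds at $p$. It holds at all primes by \cite[Theorem 4.3]{LP}, and the adelic image is open by \cite{CM}.
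\end{proof}

When $d=1$, Corollary \ref{open} shows that only finitely many fibers have extra endomorphisms. Combined with \cite{BC}, it gives Pink's Conjecture 6.1 for curves in the fibered powers of $\cA$. This particular consequence is also covered by the statement announced in \cite{OAI2}.

\section{Some examples}\label{examples}

Consider first the smooth hypersurfaces of dimension $\nu\geq3$ and of a fixed degree at least $\nu+3$. Their monodromy group $\Gamma$ is an arithmetic subgroup of a symplectic or orthogonal group \cite{Beauville}, the level is at least $3$, and the period map is quasi-finite on the moduli space. Let $S$ be a family of them which is generically finite over its image in the moduli space. Suppose that $S$ and all its conjugates have monodromy $\Gamma$. By Zariski's theorem, the last condition holds for all linear systems of a given positive dimension in a dense open subset of the Grassmannian.

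The number of conjugates of the image of $S$ that are linked to $S$ is at most a constant $b$, depending only on $\nu$ and the degree. Indeed, in the notation of Lemma \ref{links}, both $\Gamma$ and $\gamma^{-1}\Gamma\gamma$ lie in the lattice $\Gamma^+$. Only finitely many lattices contain $\Gamma$ \cite{Wang}, each has finitely many subgroups of a given index, and $\Gamma$ has finite index in its normalizer. So $\gamma$ lies in a fixed finite set of cosets of $\Gamma$. Therefore Corollary \ref{level} applies as soon as the image of $S$ has an orbit of length at least $br^4$ under some $\sigma$.

For an explicit example, let $g\geq3$, let $m>32g^5$ be prime, and let $\zeta$ be a primitive $m$-th root of unity. Consider the Jacobians of the curves
$$
y^2=(x-t)(x-\zeta)\,x(x-1)\cdots(x-2g+1).
$$
It is classical that such a pencil has monodromy algebra $\mathfrak{sp}_{2g}$. Linked pencils have isogenous abelian parts at their degenerate fibers. Fix a prime $\ell$ dividing $2^m-1$, so that $\ell>m$. At a place of $\Qbar$ above $\ell$, one of these abelian parts fails to have potentially good reduction exactly when $\zeta$ is congruent to one of $2,\dots,2g-1$. So an automorphism which sends our pencil to a linked one preserves the set of elements of order $m$ among these residues. That set contains $2$, and $(\Z/m\Z)^\times$ acts freely on the elements of order $m$. Its stabilizer thus has order at most $2g-2$.

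If $\sigma$ generates $\mathrm{Gal}(\Q(\zeta)/\Q)$, there is then no link with the $i$-th conjugate for $0<i<(m-1)/(2g-2)$, and this number exceeds $(2g)^4$. By Corollary \ref{open}, the Jacobian has open adelic Galois image for all but finitely many $t\in\Qbar$.

\end{document}
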